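# The sharp constant in the Yang–Yau inequality in large genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Lambda_1(g)$ be the supremum of $\lambda_1\cdot\mathrm{Area}$ over all Riemannian metrics on the closed orientable surface of genus $g$. We prove that $\Lambda_1(g)/g\to\pi$. The best previous asymptotic upper bound was $3.056\pi$. We also find the sharp constant for non-orientable surfaces and for $\lambda_k$ with $k=o(g)$, and we show that maximizing metrics are asymptotically hyperbolic. For the Steklov problem with $b$ boundary components, the constant $\pi$ is reached if and only if $b/g\to\infty$.

## 1. Introduction

For a closed connected surface $M$, let
$$\Lambda_k(M)=\sup_h\ \lambda_k(M,h)\,\mathrm{Area}(M,h),$$
where $0=\lambda_0<\lambda_1\le\cdots$ are the Laplace eigenvalues. Write $\Lambda_k(g)$ when $M$ is orientable of genus $g$. Let $\Sigma_1(g,b)$ be the supremum of $\sigma_1\cdot\mathrm{Length}(\partial)$ over compact orientable surfaces of genus $g$ with $b$ boundary components, where $\sigma_1$ is the first nonzero Steklov eigenvalue.

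### Previous results

The inequality of Yang and Yau [YY], as sharpened by El Soufi and Ilias, is $\Lambda_1(g)\le 8\pi\lfloor (g+3)/2\rfloor$. It gives $\limsup\Lambda_1(g)/g\le4\pi$. Karpukhin and Vinokurov [KV] lowered this constant to about $3.416\pi$, and Ros [Ro] lowered it to $4(3-\sqrt5)\pi\approx3.056\pi$.

In the other direction, Hide and Magee [HM] constructed hyperbolic surfaces of large genus with $\lambda_1\to1/4$. Anantharaman and Monk [AM] proved that, for the Weil–Petersson probability measure on moduli space,
$$\lim_{g\to\infty}\mathbb P_g\big(\lambda_1\ge\tfrac14-\varepsilon\big)=1\qquad\text{for every }\varepsilon>0.\tag{1}$$
Hence $\liminf\Lambda_1(g)/g\ge\pi$. To our knowledge, both the existence and the value of the limit have remained open.

For non-orientable surfaces, Karpukhin's bound [Ka] gives $\Lambda_1(M)\le(8\pi+o(1))|\chi(M)|$. For higher eigenvalues, Hassannezhad [Ha], improving on Korevaar, proved $\Lambda_k(g)\le ag+Bk$ with unspecified constants.

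For the Steklov problem, $\Sigma_1(g,b)\le2\pi(g+b)$ [FS] and $\Sigma_1(g,b)\le\Lambda_1(g)$ [KS1]. Linear growth in $g$ is possible with $b=1$ [CGR]. For fixed $g$, one has $\Sigma_1(g,b)\to\Lambda_1(g)$ as $b\to\infty$ [GL], with error $O_g(\log b/b)$ [KS2].

### New results

Throughout, $c$ and $C$ denote positive absolute constants, which may change from line to line. For $R\ge4$ put
$$\kappa_R=\frac14+\frac{\pi^2}{R^2}+\frac5{R^3}<1 .$$

**Theorem A.** Let $M$ be a closed surface with $\chi(M)<0$, orientable or not. For all $k\ge1$ and $R\ge4$,
$$\Lambda_k(M)\le 2\pi|\chi(M)|\,\kappa_R+Cke^R .$$

**Corollary B.**

1. $\Lambda_1(g)\le\pi g+(4\pi^3+o(1))\,g/\log^2g$, and
$$\lim_{g\to\infty}\frac{\Lambda_1(g)}g=\pi .$$
2. If $1\le k=o(g)$, then $\Lambda_k(g)\sim\pi g$. For each $a>\pi$ there is $B$ such that $\Lambda_k(g)\le ag+Bk$ for all $g\ge2$ and $k\ge1$. For $a<\pi$ there is no such $B$.
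3. For non-orientable surfaces, $\Lambda_1(M)\sim\frac\pi2|\chi(M)|$ as $|\chi(M)|\to\infty$.

In particular, a typical hyperbolic surface of large genus nearly maximizes $\lambda_1\cdot\mathrm{Area}$ among all metrics. The next theorem is a converse.

**Theorem C.** Consider a sequence of closed orientable hyperbolic surfaces $(X,h_0)$ of genus $g\to\infty$. Let $h=\rho h_0$, with $\rho\ge0$ smooth, satisfy $\lambda_1(h)\mathrm{Area}(h)\sim\pi g$, and scale $h$ so that $\lambda_1(h)=1/4$. Then, with all quantities measured in $h_0$:

1. For every $L$, the set of points with injectivity radius at most $L$ has area $o(g)$. That is, $X$ Benjamini–Schramm converges to the hyperbolic plane.
2. $\big|\int_X(\rho-1)f\big|\le o(\sqrt g)\,\|f\|_{H^1(X)}$, uniformly in $f$.
3. If each $(X,h)$ admits a map to a unit sphere whose components are first eigenfunctions, then $\int_X|\rho-1|=o(g)$.

Maximizers for $\Lambda_1(g)$ exist in every genus, and they are induced by branched minimal immersions into spheres by first eigenfunctions [Pe, KPS]. These minimal surfaces have $\lambda_1=2$. They therefore have area $(\frac\pi2+o(1))g$, and their metrics are asymptotic, in the sense of part 3, to metrics of curvature $-8$. Song [So] obtained minimal surfaces with this limiting curvature by a different, random construction.

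**Theorem D.** Put $\beta=b/(g-1)$ and $\omega(\beta)=\log(3+\beta)/(3+\beta)$. There is a sequence $\delta_g\to0$ such that, for all $g\ge2$ and $b\ge1$,
$$\pi-C\omega(\beta)-\delta_g\ \le\ \frac{\Sigma_1(g,b)}g\ \le\ \pi-c\,\omega(\beta)+\delta_g .$$
Hence, as $g\to\infty$, we have $\Sigma_1(g,b)\sim\pi g$ if and only if $b/g\to\infty$. If $b=o(g)$, then
$$\limsup\frac{\Sigma_1(g,b)}g\le2(\sqrt2-1)^{\sqrt2}\,\pi<0.576\,\pi .$$

The last bound improves the constant $2\pi$ from [FS]. We do not claim that it is sharp.

### Method and credit

The lower bound in Theorem D uses the idea of Han, He and Hong [HHH] of treating an extremal problem over all metrics through hyperbolic surfaces of large genus. They cut a bordered surface out of a closed Weil–Petersson random surface, and use a wide collar to show that it inherits expansion. Section 6 follows this scheme, using conformally long collars and transferring the spectral gap itself in place of the Cheeger constant.

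The main new step shows that the hyperbolic approach loses nothing. The earlier upper bounds for $\Lambda_1(g)$ use holomorphic maps, balanced by projective transformations. We instead average test functions supported in hyperbolic balls. No balancing is needed, because a metric with large $\lambda_1\cdot\mathrm{Area}$ has only a small fraction of its area in each such ball.

The averaging is a form of the IMS localization formula. The test functions are related to the embeddings in [BCG], and we push them down from the universal cover as in [BMP]. Section 4 borrows a Cauchy–Schwarz argument from [KNPS], and combines Bochner's formula with a stability inequality as in [KS3]. Section 5 uses the classical method of interior parallels.

## 2. The first eigenvalue

Let $X=\Gamma\backslash\mathbb H$ be a closed hyperbolic surface, of area $A=2\pi|\chi(X)|$. Distances, gradients and unlabelled integrals are hyperbolic. Balls in $X$ are images of balls in $\mathbb H$, so the following hold whatever the injectivity radius.

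* A ball of radius $r\le5$ has area at most $Cr^2$. It is covered by $N$ balls of radius $r/2$, where $N$ is an absolute constant.
* A ball of radius $R\ge1$ is covered by $Ce^R$ balls of radius $1/2$.

Let $\Omega$ be either $X$ or a smooth compact connected subdomain, and put $E_\Omega(f)=\int_\Omega|\nabla f|^2$. Let $\mu\neq0$ be a measure on $\Omega$ with bounded density with respect to area, or with respect to arclength on $\partial\Omega$. Write $|\mu|$ for its mass, and set
$$\lambda_k(\Omega,\mu)=\inf_F\ \sup_{f\in F\setminus\{0\}}\frac{E_\Omega(f)}{\int f^2d\mu}.$$
Here $F$ runs over the $(k+1)$-dimensional spaces of Lipschitz functions that inject into $L^2(\mu)$.

The energy is conformally invariant. So if $\mu$ is the area measure of a conformal metric on $X$, these are its Laplace eigenvalues. If $\mu$ is the boundary length measure of a conformal metric on $\Omega$, they are its Steklov eigenvalues. By uniformization and scaling, Theorem A amounts to bounding $|\mu|$ when $\lambda_k(X,\mu)=1$.

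Suppose that $\lambda_1(\Omega,\mu)=1$. Taking $F=\mathrm{span}\{1,f\}$ gives
$$\int f^2d\mu-\frac1{|\mu|}\Big(\int f\,d\mu\Big)^2\le E_\Omega(f).$$
If $f$ vanishes outside a set $B$, the Cauchy–Schwarz inequality then gives
$$\Big(1-\frac{\mu(B)}{|\mu|}\Big)\int f^2d\mu\le E_\Omega(f).\tag{2}$$

**Lemma 1 (non-concentration).** If $\lambda_1(\Omega,\mu)=1$, then $\mu(B(x,R))\le C_1e^R$ for all $x\in X$ and $R\ge1$, where $C_1$ is absolute.

*Proof.* Let $m(r)=\sup_x\mu(B(x,r))$. By the covering property it suffices to bound $m(1)$.

For $r\le1$, the function $\min\{1,(2-d(x,\cdot)/r)_+\}$ has energy at most an absolute constant $K$. So (2) shows that
$$m(2r)\le|\mu|/2\quad\Longrightarrow\quad m(r)\le2K .$$
If $|\mu|\le4N^2K$, there is nothing to prove. Otherwise, $m(r/2)\le2K$ implies $m(2r)\le2N^2K\le|\mu|/2$, and hence $m(r)\le2K$.

Since $\mu$ has no atoms and $X$ is compact, $m(r)\to0$ as $r\to0$. Induction over dyadic radii now gives $m(1)\le2K$. ∎

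Fix $R\ge4$. Define
$$\varphi(r)=c_R\,e^{-r/2}\sin(\pi r/R)\quad(0\le r\le R),\qquad \varphi(r)=0\quad(r\ge R),$$
with $c_R>0$ chosen so that $2\pi\int\varphi^2\sinh r\,dr=1$.

Put $w=\sin(\pi r/R)$. Since $e^{-r}\sinh r=\frac12(1-e^{-2r})$ and $|w|\le\pi r/R$,
$$c_R^{-2}\int\varphi'^2\sinh r\,dr\le\frac12\int_0^R\Big(w'-\frac w2\Big)^2dr=\frac R4\Big(\frac14+\frac{\pi^2}{R^2}\Big),$$
$$c_R^{-2}\int\varphi^2\sinh r\,dr\ge\frac R4-\frac{\pi^2}{2R^2}\int_0^\infty r^2e^{-2r}dr=\frac R4\Big(1-\frac{\pi^2}{2R^3}\Big).$$
Dividing, and using $R\ge4$, we obtain
$$2\pi\int\varphi'^2\sinh r\,dr\le\kappa_R.\tag{3}$$

For $x,y\in X$ with lifts $\tilde x,\tilde y\in\mathbb H$, define
$$u_y(x)=\Big(\sum_{\gamma\in\Gamma}\varphi\big(d(\tilde x,\gamma\tilde y)\big)^2\Big)^{1/2},\qquad q(x)=\int_X|\nabla u_y(x)|^2\,dy .$$
Gradients are taken in $x$. The sum is locally finite, so $u_y(x)$ is Lipschitz on $X\times X$. For each $x$, the function $u_y$ is smooth near $x$ for almost every $y$. Also, $u_y$ vanishes outside $B(y,R)$.

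**Lemma 2.** For every $x$ we have $\int_Xu_y(x)^2dy=1$ and $q(x)\le\kappa_R$. For every Lipschitz $f$,
$$\int_XE_\Omega(fu_y)\,dy=\int_\Omega\big(|\nabla f|^2+qf^2\big).$$

*Proof.* Unfolding the sum gives $\int_Xu_y(x)^2dy=\int_{\mathbb H}\varphi(d(\tilde x,z))^2dz=1$.

By Cauchy–Schwarz, $|\nabla u_y(x)|^2\le\sum_\gamma\varphi'(d(\tilde x,\gamma\tilde y))^2$ for almost every $y$. Unfolding again and using (3) gives $q\le\kappa_R$.

Differentiating the first identity gives $\int_Xu_y\nabla u_y\,dy=0$. So the cross term in $|\nabla(fu_y)|^2$ integrates to zero in $y$, which proves the last formula. ∎

**Proposition 3.** Suppose that $\lambda_1(\Omega,\mu)=1$, and put $\theta=1-C_1e^R/|\mu|$. Then, for every Lipschitz $f$,
$$\theta\int f^2d\mu\ \le\ \int_\Omega\big(|\nabla f|^2+qf^2\big)\ \le\ \int_\Omega\big(|\nabla f|^2+\kappa_Rf^2\big).\tag{4}$$

*Proof.* By (2) and Lemma 1, $\theta\int f^2u_y^2\,d\mu\le E_\Omega(fu_y)$ for every $y$. Integrate in $y$ and apply Lemma 2. ∎

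Taking $f=1$ gives
$$|\mu|\le\kappa_RA+C_1e^R.$$
This proves Theorem A for $k=1$.

## 3. Higher eigenvalues and Corollary B

We use the following theorem of Grigor'yan, Netrusov and Yau [GNY, Corollary 3.2].

> Let $Z$ be a compact metric space in which every ball is covered by $N'$ balls of half the radius. Let $\nu$ be a finite non-atomic measure on $Z$. For every $j\ge1$ there are $j$ annuli $\{r_i\le d(a_i,\cdot)<s_i\}$, each of measure at least $c(N')\nu(Z)/j$, whose doubles $\{r_i/2\le d(a_i,\cdot)<2s_i\}$ are pairwise disjoint.

*Proof of Theorem A.* Assume that $\lambda_k(X,\mu)=1$.

**Step 1.** There is an absolute constant $K$ with the following property. If $\mu(B(x,1))\ge Kj$ for an integer $j\ge1$, then there are $j$ Lipschitz functions that vanish outside $B(x,2)$, are nonzero on pairwise disjoint sets, and have Rayleigh quotient at most $1/2$.

To see this, apply the quoted theorem to $Z=\overline{B(x,2)}$, with the restricted distance, and to $\nu=\mu|_{B(x,1)}$. The constant $N'$ is absolute. For each annulus, take the piecewise linear function of $d(a_i,\cdot)$ that equals $1$ on the annulus and $0$ outside its double. Its energy on $Z$ is at most $C$, because $\mathrm{Area}(Z\cap B(a_i,t))\le Ct^2$ for all $t>0$.

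Multiply these functions by $\min\{1,(2-d(x,\cdot))_+\}$. Each product has energy at most $C$ and squared $L^2(\mu)$ norm at least $cK$. It remains to choose $K$ large.

**Step 2.** The set $H=\{x:\mu(B(x,1))\ge K\}$ satisfies $\mu(H)\le Ck$.

Put $H_1=H$. While $H_i\ne\emptyset$, choose $x_i\in H_i$ such that
$$m_i:=\mu(B(x_i,1))\ge\tfrac12\sup_{x\in H_i}\mu(B(x,1)),$$
and put $H_{i+1}=H_i\setminus B(x_i,4)$. The process stops, by compactness.

The set $H_i\cap B(x_i,4)$ is covered by at most $C$ unit balls centred in $H_i$, so $\mu(H)\le C\sum m_i$. The balls $B(x_i,2)$ are disjoint, so Step 1 and $\lambda_k=1$ give $\sum\lfloor m_i/K\rfloor\le k$. Since each $m_i\ge K$, we conclude that $\sum m_i\le2Kk$.

**Step 3.** Let $\mu'=\mu|_{X\setminus H}$. If $\mu'=0$, Step 2 finishes the proof. Otherwise $\lambda_k(X,\mu')\ge1$, because $\mu'\le\mu$.

A ball of radius $1/2$ containing a point $z\notin H$ lies in $B(z,1)$. So every ball of radius $1/2$ has $\mu'$-mass at most $K$, and $\mu'(B(y,R))\le Ce^R$ for all $y$.

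The map $H^1(X)\to L^2(\mu')$ is compact. Let $f_0,\dots,f_{k-1}$ be the first $k$ eigenfunctions, orthonormal in $L^2(\mu')$. Then
$$\int u_y^2\,d\mu'\le E_X(u_y)+\sum_{j<k}\Big(\int u_yf_j\,d\mu'\Big)^2\le E_X(u_y)+Ce^R\sum_{j<k}\int u_y^2f_j^2\,d\mu' .$$
Integrating in $y$ gives $|\mu'|\le\kappa_RA+Cke^R$. Adding the bound from Step 2 completes the proof. ∎

*Proof of Corollary B.* For part 1, take $R=\log g-3\log\log g$ in Theorem A. The matching lower bound follows from (1), since a hyperbolic surface of genus $g$ has area $4\pi(g-1)$.

For part 2, take $R=\frac12\log(g/k)$ for the first claim, and a fixed $R$ with $4\pi\kappa_R\le a$ for the second. The lower bounds follow from $\Lambda_k\ge\Lambda_1$.

For part 3, take $R=\frac12\log|\chi(M)|$. Every non-orientable closed surface is obtained from an orientable one by adding one or two cross-caps. The lower bound therefore follows from part 1 and the inequality $\Lambda_1(M\#\mathbb{RP}^2)\ge\Lambda_1(M)$ [KPS]. ∎

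## 4. Proof of Theorem C

Let $\mu$ have density $\rho/4$. Then $\lambda_1(X,\mu)=1$ and $|\mu|=(\frac14+o(1))A$. Take $R=\frac12\log g$ in Proposition 3, so that $\theta\to1$ and $\kappa_R\to\frac14$.

**Part 1.** Taking $f=1$ in (4) gives $\int_X(\kappa_R-q)=o(A)$, and the integrand is nonnegative. It therefore suffices to show that, for large $R$, we have $\kappa_R-q(x)\ge c_L>0$ whenever $\mathrm{inj}(x)\le L$. Here $c_L$ denotes positive constants depending only on $L$.

Use the disc model with $\tilde x=0$. Write $\varphi(z)=\varphi(d(0,z))$ and $G(z)=-\varphi'(d(0,z))\,z/|z|$. Thus $G(z)$ is the gradient at $0$ of $\varphi(d(\cdot,z))$, expressed in an orthonormal frame.

For $z$ lying over $y\in X$, put $a(z)=\nabla u_y(x)/u_y(x)$, with $a(z)=0$ if $u_y(x)=0$. The function $a$ is $\Gamma$-invariant. Expanding the square gives, for almost every $z$,
$$\sum_\gamma|G(\gamma z)-\varphi(\gamma z)a(z)|^2=\sum_\gamma|G(\gamma z)|^2-|\nabla u_y(x)|^2 .$$
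Unfolding and using (3), we obtain
$$\kappa_R-q(x)\ge\int_{\mathbb H}|G-\varphi a|^2.\tag{5}$$

Some nontrivial element of $\Gamma$ moves $0$ by at most $2L$. The displacements of its powers tend to infinity in steps of at most $2L$, so some power $\gamma$ satisfies $1\le d(0,\gamma0)\le2L+1$. The isometries satisfying these two inequalities form a compact set that does not contain the identity. Hence
$$\int_{S^1}|\xi-\gamma\xi|^2d\xi\ge c_L .\tag{6}$$

Let $D=\{R/3\le d(0,z)\le2R/3\}$. The measure $\varphi^2dz$ on $D$ is rotation invariant and has mass at least $c$. For $z\in D$ we have $|d(0,\gamma z)-d(0,z)|\le2L+1$, so $\varphi(\gamma z)\ge c_L\varphi(z)$ when $R$ is large.

Put $V=G/\varphi$. Since $-\varphi'/\varphi=\frac12-\frac\pi R\cot\frac{\pi r}R$, we have
$$V(z)-V(\gamma z)=\tfrac12(\xi-\gamma\xi)+o(1),\qquad\xi=z/|z|,$$
as $R\to\infty$, uniformly for $z\in D$ and for $\gamma$ in the compact set above.

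Restrict the integral in (5) first to $D$ and then to $\gamma D$, and add the two inequalities. Since $a(\gamma z)=a(z)$,
$$
\begin{aligned}
2(\kappa_R-q(x))&\ge c_L\int_D\varphi(z)^2\big(|V(z)-a(z)|^2+|V(\gamma z)-a(z)|^2\big)\,dz\\
&\ge\frac{c_L}2\int_D\varphi(z)^2|V(z)-V(\gamma z)|^2\,dz .
\end{aligned}
$$
By (6), for large $R$ the last expression is bounded below by a positive constant depending only on $L$.

**Part 2.** By (4), the quadratic form
$$Q(f)=\int_X\big(|\nabla f|^2+(\kappa_R-\theta\rho/4)f^2\big)$$
is nonnegative. It satisfies $Q(1)=o(A)$ and $Q(f)\le\|f\|_{H^1}^2$. The Cauchy–Schwarz inequality for $Q$ gives
$$\Big|\int_X(\kappa_R-\theta\rho/4)f\Big|\le o(\sqrt A)\,\|f\|_{H^1}.$$
The claim follows, because $4\kappa_R/\theta\to1$ and $|\int f|\le\sqrt A\,\|f\|_{H^1}$.

**Part 3.** Let $\Phi$ be the given map, so $|\Phi|=1$ and $-\Delta\Phi=\frac\rho4\Phi$, where $\Delta=\operatorname{div}\nabla$. Then $e:=|\nabla\Phi|^2=\rho/4$. Bochner's formula in curvature $-1$ gives
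$$\int|\nabla^2\Phi|^2=\int e^2+\int e .$$
The component of $\nabla^2\Phi$ along $\Phi$ has trace $-e$, so its squared norm is at least $e^2/2$. The norm of the component orthogonal to $\Phi$ is at least $|\nabla\sqrt e|$ almost everywhere. Therefore
$$\int|\nabla\sqrt e|^2\le\tfrac12\int e^2+\int e .$$

Apply (4) to the Lipschitz function $\sqrt e$. This gives $\theta\int e^2\le\frac12\int e^2+2\int e$. Once $\theta\ge3/4$, it follows that $\int e^2\le8\int e=O(A)$. Hence $f=\sqrt\rho-1$ satisfies $\|f\|_{H^1}=O(\sqrt A)$.

Part 2 now gives $\int(\rho-1)(\sqrt\rho-1)=o(A)$. Finally,
$$\Big(\int|\rho-1|\Big)^2\le\int(\rho-1)(\sqrt\rho-1)\cdot\int(\sqrt\rho+1)=o(A^2).\qquad∎$$

## 5. The upper bounds in Theorem D

We use the circle uniformization theorem [HS]: an open Riemann surface of finite genus with at most countably many ends is conformal to a domain in a closed surface of constant curvature whose complementary components are round discs or points.

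Apply it to the interior of a compact bordered surface of genus $g\ge2$. None of the ends is a puncture, and the conformal map extends smoothly to the boundary. So we may assume that our surface is
$$\Omega=X\setminus\bigcup_{i=1}^bB(p_i,r_i),$$
where $X$ is hyperbolic of genus $g$ and the closed discs are embedded and disjoint. Let $\mu$ be the boundary length measure of the given metric, scaled so that $\sigma_1=1$. We must bound $|\mu|$.

Let $d(x)$ be the distance from $x$ to the union of the discs, and let $S(t)=\mathrm{Area}\{x\in X:d(x)\le t\}$.

**Lemma 4.** The function $S$ is Lipschitz on $[0,\infty)$, and $S'^2\le S^2+4\pi bS$ almost everywhere.

*Proof.* Let $t_i(\vartheta)$ be the cut time of the normal geodesic leaving the $i$-th circle at angle $\vartheta$. The cut locus has area zero, so
$$S(t)=\sum_i\int_0^{2\pi}\Big(\cosh\big(r_i+\min\{t,t_i(\vartheta)\}\big)-1\Big)\,d\vartheta .$$
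In particular, $S$ is Lipschitz.

Let $\alpha_i\le2\pi$ be the measure of $\{\vartheta:t_i(\vartheta)>t\}$, and put $a_i=\alpha_i(\cosh(r_i+t)-1)$. Then $\sum a_i\le S(t)$. For almost every $t$, Cauchy–Schwarz gives
$$S'(t)=\sum_i\alpha_i\sinh(r_i+t)=\sum_i\sqrt{a_i(a_i+2\alpha_i)}\le\sqrt{S(S+4\pi b)}.\qquad∎$$

Put $s=S(0)/A\in(0,1)$ and $\zeta=S(d)/A$. The function $\zeta$ equals $s$ on $\partial\Omega$, and it pushes the area measure of $\Omega$ forward to $A\,dx$ on $[s,1]$. Since $4\pi b/A=\beta$, Lemma 4 gives $|\nabla\zeta|^2\le\zeta^2+\beta\zeta$ almost everywhere.

Let $F$ be Lipschitz on $[s,1]$ with $F(s)=1$. Applying (4) to $f=F(\zeta)$, and using $\kappa_R\ge1/4$, gives
$$|\mu|\le\kappa_RA\,J(F)+C_1e^R,\qquad J(F)=\int_s^1\big(4(x^2+\beta x)F'^2+F^2\big)\,dx .$$
Note that $\inf_FJ(F)\le J(1)\le1$. Taking $R=\frac12\log g$, we obtain
$$|\mu|\le\pi g\,\inf_FJ(F)+o(g),\tag{7}$$
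uniformly in $b$ and in the metric. The finitely many genera with $R<4$ are absorbed into $\delta_g$ by taking $R=4$.

**General $\beta$.** Put $B=3+\beta$ and $\ell=\frac12\log B$. If $s\ge B^{-1/2}$, then $J(1)=1-s\le1-\omega(\beta)$.

If $s<B^{-1/2}$, take $F=1-v$, where
$$v(x)=\tau\log_+(x\sqrt B),\qquad\tau=\frac1{40B}.$$
Then $0\le v\le1$, so $F^2\le1-v$. Since $\ell\ge\frac12\log3$ and $x^2+\beta x\le Bx$,
$$\int_s^1v\,dx=\tau(\ell-1+e^{-\ell})\ge\frac{\tau\ell}5,\qquad\int_s^14(x^2+\beta x)v'^2dx\le4B\tau^2\ell=\frac{\tau\ell}{10}.$$
Hence $J(F)\le1-\omega(\beta)/800$. Together with (7), this proves the general upper bound.

**Small $\beta$.** Put $p=(\sqrt2-1)/2$. Let $F$ be the multiple of $(1+p)x^p+px^{-1-p}$ with $F(s)=1$. It satisfies $(4x^2F')'=F$ and $F'(1)=0$. Integration by parts gives
$$J_0(s):=\int_s^1(4x^2F'^2+F^2)\,dx=-4s^2F'(s)=\frac{s\,(1-s^{\sqrt2})}{p+(1+p)s^{\sqrt2}} .$$
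With $t=s^{\sqrt2}$, the critical point equation for $J_0$ is $(1+p)t^2+t-p=0$. Its positive root is $t=(\sqrt2-1)^2$, so $\max J_0=2(\sqrt2-1)^{\sqrt2}$.

Finally, $J(F)\le(1+\beta/s)J_0(s)\le J_0(s)+\beta/p$. Now (7) gives the bound for $b=o(g)$. ∎

## 6. The lower bound in Theorem D

Following [HHH], we cut our surface out of a random closed one. By Mirzakhani [Mi, Theorem 4.2], for small fixed $\varepsilon$ and large $g$, the Weil–Petersson probability that the systole is at most $\varepsilon$ is at most $C\varepsilon^2$. Together with (1), this gives an absolute $r_0>0$ and, in every large genus, a hyperbolic surface $X$ with
$$\mathrm{inj}(X)\ge r_0,\qquad\lambda:=\min\{\lambda_1(X),\tfrac14\}=\tfrac14-o(1).$$

We may assume that $\beta$ exceeds a large absolute constant, since otherwise the claimed lower bound is negative for large $C$. Put $\eta=2/\sqrt\beta$, so that $\pi\eta^2b=A$ and $4\eta<r_0$.

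Choose a maximal $2\eta$-separated set $p_1,\dots,p_n$ in $X$. The balls $B(p_i,\eta)$ are embedded and disjoint, so $n\le b$. The balls $B(p_i,2\eta)$ cover $X$. Let
$$\Omega=X\setminus\bigcup_iB(p_i,\eta^2).$$
Then $\mathrm{Area}(\Omega)\ge(1-C\eta^2)A$.

**Step 1: the collars transfer the spectral gap.** We claim that the first nonzero Neumann eigenvalue $\tau$ of $\Omega$ satisfies $\tau\ge(1-C\eta^2)\lambda$.

We may assume that $\tau\le1$. Let $\psi$ be a corresponding eigenfunction. Each collar $\{\eta^2\le r\le\eta\}$, where $r=d(p_i,\cdot)$, is a cylinder $[0,T]\times S^1$ with metric $\sinh^2r\,(dt^2+d\vartheta^2)$, and $T=\log(1/\eta)+O(1)$. The Fourier coefficients of $\psi$ on the collar satisfy
$$\psi_m''=(m^2-\tau\sinh^2r)\,\psi_m,\qquad\psi_m'(0)=0 .$$
For $m\ne0$, ODE comparison gives $|\psi_m(t)|\ge|\psi_m(0)|\cosh\alpha t$, where $\alpha^2=1-\sinh^2\eta$. So the energy of $\psi$ on the collar is at least
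$$2\pi\sum_m m^2|\psi_m(0)|^2\int_0^T\cosh^2(\alpha t)\,dt\ \ge\ c\,\eta^{-2}\cdot2\pi\sum_m|m|\,|\psi_m(0)|^2 .$$

The quantity $2\pi\sum|m||\psi_m(0)|^2$ is the energy of the harmonic extension of $\psi$ into the hole. Extending into all the holes therefore gives a function $\hat\psi$ on $X$ with $E_X(\hat\psi)\le(1+C\eta^2)E_\Omega(\psi)$. The claim follows from
$$\lambda\int_\Omega\psi^2\le\lambda\min_{a\in\mathbb R}\int_X(\hat\psi-a)^2\le E_X(\hat\psi)\le(1+C\eta^2)\,\tau\int_\Omega\psi^2 .$$

**Step 2: the torsion function is small.** Let $v$ solve $-\Delta v=1$ in $\Omega$, with $v=0$ on $\partial\Omega$. Put $m=\max v$, and choose $p_i$ within distance $2\eta$ of a maximum point. Write $r=d(p_i,\cdot)$.

Let $H(r)$ be the radial harmonic function with $H(\eta^2)=0$ and $H(4\eta)=1$. Since $\Delta r^2\ge4$, the maximum principle on $\Omega\cap B(p_i,4\eta)$ gives
$$v\le mH(r)+\frac{16\eta^2-r^2}4 .$$
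Thus $m\le mH(2\eta)+4\eta^2$. The function $H$ is affine in $\log\tanh(r/2)$, so $1-H(2\eta)\ge c/\log(1/\eta)$. Hence
$$m\le C\eta^2\log(1/\eta)<1 .$$

**Step 3: the boundary metric.** Let $w=-\partial_\nu v$, where $\nu$ is the outer normal of $\Omega$. Then $w>0$ by Hopf's lemma, and $\int_{\partial\Omega}w=\mathrm{Area}(\Omega)$. Give $\Omega$ a smooth conformal metric with boundary length element $w\,ds$.

Put $t=\min\{\tau,1\}(1-m)^2$ and $W=1-tv$. Then $1-m\le W\le1$ and $\Delta W=t$. On the boundary, $W=1$ and $\partial_\nu W=tw$. For $f=Wu$, integration by parts gives
$$E_\Omega(f)=\int_\Omega W^2|\nabla u|^2-t\int_\Omega Wu^2+t\int_{\partial\Omega}wf^2 .$$
If $\int_\Omega u=0$, then
$$\int_\Omega W^2|\nabla u|^2\ge t\int_\Omega u^2\ge t\int_\Omega Wu^2.$$
So $E_\Omega(f)\ge t\int_{\partial\Omega}wf^2$ on a subspace of codimension one. By the min–max principle, $\sigma_1\ge t$.

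Combining the three steps, we obtain
$$\Sigma_1(g,n)\ge t\,\mathrm{Area}(\Omega)\ge\lambda A\big(1-C\eta^2\log(1/\eta)\big)\ge\big(\pi-C\omega(\beta)-o(1)\big)g ,$$
where the $o(1)$ depends only on $g$. Finally, $\Sigma_1(g,b)$ is nondecreasing in $b$ (see [KKMS]), and $n\le b$. This completes the proof of Theorem D. ∎
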